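\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\title[Local smoothing for convex phases]{Local smoothing and square function estimates for convex phases of constant rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

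\begin{abstract}
We prove the sharp local smoothing estimate for $e^{ith(D)}$, in every dimension, whenever $h$ is smooth and convex and its Hessian has constant rank. In particular, the local smoothing conjecture holds for every cone with positively curved cross-section. It also holds for translation-invariant Fourier integral operators of positive curvature that satisfy Bourgain's condition. We prove the sharp reverse square function estimate in the same generality. The round cone was recently treated by OpenAI using the quaternionic Hessian, and we show how to run that method without the symmetries of a quadric.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Local smoothing and Bourgain's condition}
We start from the local smoothing conjecture for a general convex cone.

\begin{conjecture}\label{conj}
Let $m\ge2$, and let $\phi\in C^\infty(\R^m\setminus0)$ be positive and homogeneous of degree one. Assume that $\{\phi=1\}$ has everywhere positive Gaussian curvature. If $\frac{2m}{m-1}\le p<\infty$ and $\alpha>\frac{m-1}2-\frac mp$, then
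\[
\|e^{it\phi(D)}f\|_{L^p(\R^m\times[1,2])}\lesssim\|f\|_{W^{\alpha,p}(\R^m)}.
\]
\end{conjecture}

The case $\phi(\xi)=|\xi|$ is due to Sogge \cite{So}. It implies the Bochner--Riesz, restriction and Kakeya conjectures. By the work of Gao, Liu and Xi \cite{GLX}, it therefore also implies the Nikodym conjecture on manifolds of constant curvature.

Wolff \cite{Wo} obtained the first sharp estimates, and Bourgain and Demeter \cite{BD} reached $p\ge\frac{2(m+1)}{m-1}$. Guth, Wang and Zhang \cite{GWZ20} settled $m=2$, and their result was extended to variable coefficients in \cite{GLMX}. Gan, He, Li and Wu \cite{GHLW} proved the range $p\ge2+\frac8{3m-3}$ for odd $m$ and a comparable range for even $m$, later improved by X.~Wang \cite{XW1}. These last results hold for all Fourier integral operators of positive curvature. For that class the conjectured range is false when $m\ge3$, because of Kakeya compression \cite{MS}.

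In October 2026, OpenAI \cite{OAI} announced a proof for $\phi(\xi)=|\xi|$ in all dimensions; see the exposition \cite{XW2}. Temur \cite{Te} deduced square function estimates for the round cone and for elliptic quadrics, and the estimate was transferred to hyperbolic space in \cite{Hyp}. All of these results rest on quadrics. Our main theorem removes this restriction and allows any number of flat directions.

\begin{theorem}\label{main}
Let $d\ge1$ and $k\ge0$. Let $h$ be a smooth real function on an open set $\mathcal O\subset\R^{d+k}$, whose Hessian is positive semidefinite of rank $d$ at every point. Let $a\in C_c^\infty(\mathcal O)$. Then for $2\le p\le\frac{2(d+1)}d$, $\epsilon>0$ and $R\ge1$,
\[
\|e^{-ith(D)}a(D)f\|_{L^p(\R^{d+k}\times[-R,R])}\le C_\epsilon R^{\frac1p+\epsilon}\|f\|_{L^p(\R^{d+k})}.
\]
\end{theorem}

The range of $p$ is optimal. Indeed, $\hat f=e^{iRh}\bar a$ satisfies $\|f\|_p\lesssim R^{-d(1/2-1/p)}$ by Plancherel and stationary phase, while the solution has size $\sim1$ on a small ball at time $R$. The case $k=1$ contains the cones.

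\begin{corollary}\label{cor1}
Conjecture \ref{conj} holds for every $m\ge2$ and every $\phi$.
\end{corollary}

Bourgain's condition, introduced in \cite{GWZ24}, is expected to single out the phases that obey the Euclidean estimates. For translation-invariant phases it takes the following form.

\begin{definition}
A phase $\langle x,y\rangle+\psi(t;y)$, with $\psi(0;y)=0$ and $\nabla_y^2\partial_t\psi$ nondegenerate, satisfies \emph{Bourgain's condition} if $\nabla_y^2\partial_t^2\psi$ is a scalar multiple of $\nabla_y^2\partial_t\psi$ at every point.
\end{definition}

Such phases were straightened in \cite{GLX}. Combining that result with Theorem \ref{main} gives sharp local smoothing for the associated propagators.

\begin{corollary}\label{cor2}
Let $m\ge3$. Let $\psi(t;\xi)$ be smooth near $(0;e_m)$ and homogeneous of degree one in $\xi\in\R^m$. Suppose that $\langle x,y\rangle+\psi(t;y,1)$ satisfies Bourgain's condition and that $\nabla_y^2\partial_t\psi$ is definite. If $a$ is smooth and supported sufficiently near $e_m$, and $t_0$ is small, then
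\[
\|e^{i\psi(t;D)}a(D/\lambda)f\|_{L^p(\R^m\times[-t_0,t_0])}\le C_\epsilon\lambda^\epsilon\|f\|_p,\qquad 2\le p\le\tfrac{2m}{m-1},\quad\lambda\ge1.
\]
\end{corollary}

\subsection{Square functions}
The same proof gives the reverse square function estimate, which for cones goes back to \cite{Mo}.

\begin{theorem}\label{sq}
Let $h$ be as in Theorem \ref{main}, and let $p=\frac{2(d+1)}d$. Let $f_\tau$ be Schwartz functions with Fourier supports in a fixed compact subset of $\mathcal O$. Suppose that $\nabla h(\supp\hat f_\tau)\subset B(v_\tau,R^{-1/2})$, where the points $v_\tau$ are $R^{-1/2}$-separated. Then the waves $u_\tau=e^{-ith(D)}f_\tau$ satisfy
\[
\Big\|\sum_\tau u_\tau\Big\|_{L^p(\R^{d+k}\times[-R,R])}\le C_\epsilon R^\epsilon\Big\|\Big(\sum_\tau|u_\tau|^2\Big)^{1/2}\Big\|_{L^p(\R^{d+k}\times[-R,R])}.
\]
\end{theorem}

To our knowledge, when $d\ge2$ both theorems are new for general non-quadratic cones and for $k\ge2$.

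We majorize a weight by a quaternionic plurisuperharmonic function, and pair the majorant with a positive current built from the wave. The use of the quaternionic Hessian together with a conserved current is due to \cite{OAI}. Our computation for the unperturbed paraboloid should be regarded as a version of theirs, although no result of \cite{OAI} is used. The calculus comes from Alesker \cite{Al}, Wan and Wang \cite{WW}, and W.~Wang \cite{Wa}. The regularity argument follows Bedford and Taylor \cite{BT}, and the integral inequality follows B\l ocki \cite{Bl}.

Two difficulties appear for general $h$. First, there is no symmetry group from which to obtain regularity of the majorant. We construct it on a larger homogeneous space, which carries all polynomial phases at once, and then average. Second, the current is no longer conserved. We show that the error is a small multiple of the weighted energy itself, by a Caccioppoli inequality for Hermite windows.

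\begin{remark}
We fall short of the full conjecture of \cite{GWZ24} in two ways. Convexity is essential to our proof, so indefinite Hessians are not covered; see \cite{GuoLX} for negatively curved surfaces in $\R^3$. Nor do we treat general variable-coefficient phases under Bourgain's condition, which need not be straightenable \cite{Na}.
\end{remark}

\subsection{Organization}
Section \ref{red} reduces both theorems to one estimate for polynomial models. Section \ref{maj} constructs the majorant, and Section \ref{cur} studies the current. Section \ref{fin} completes the proofs and derives the corollaries.

\section{Reduction to polynomial models}\label{red}

From now on $n=d+1$ and $p=2n/d$, so that $p/2$ is the exponent dual to $n$. Space and frequency variables are $X=(x,z)$ and $\zeta=(\xi,\lambda)$, both in $\R^d\times\R^k$. Fix a small $\eta>0$ and an integer $M\ge2+1/\eta$. For large $R$, put
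\[
\theta=R^{-\eta},\qquad I_R=\{R/2\le|t|\le2R\}.
\]
Implicit constants may depend on $\eta$, $h$ and $a$. In an exponent, $C$ depends only on $d$ and $k$.

\begin{definition}
Let $\Pi(v,\lambda)=P_0(v)+\sum_{l=1}^k\lambda_lP_l(v)$, where the $P_l$ are real polynomials on $\R^d$ of degree at most $M$ with coefficients $O(\theta)$. The equation $\xi=v+\nabla_v\Pi(v,\lambda)$ determines a bounded smooth function $v=v(\zeta)$ for $|\zeta|\le2$. The \emph{model phase} associated with $\Pi$ is
\[
h(\zeta)=v\cdot\xi-\tfrac12|v|^2-\Pi(v,\lambda).
\]
\end{definition}

\begin{prop}\label{model}
Let $h$ be a model phase. Let $f=\sum_\tau f_\tau$ be a sum of at most $R^C$ Schwartz functions with Fourier supports in the unit ball. Assume that each ball of radius $R^{\eta-1/2}$ meets at most $B$ of the sets $v(\supp\hat f_\tau)$. Set
\[
Sf=\Big(\sum_\tau|f_\tau|^2\Big)^{1/2},\qquad\|f\|_*=\|\langle X/R\rangle^{d+k+1}Sf\|_p.
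\]
Then
\[
\|e^{-ith(D)}f\|_{L^p(\R^{d+k}\times I_R)}\lesssim B^{1/2}R^{\frac1p+5\eta}\|f\|_*.
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{main} and \ref{sq}, assuming Proposition \ref{model}]
We claim that
\begin{equation}\label{both}
\|e^{-ith(D)}a(D)f\|_{L^p(\R^{d+k}\times I_{R_0})}\lesssim R_0^{\frac1p+C\eta}\|Sf\|_p,
\end{equation}
both when there is a single piece and when the pieces are as in Theorem \ref{sq} with parameter $R_0$.

The first case, summed over dyadic $R_0$ and interpolated with Plancherel, gives Theorem \ref{main}. In the second case, to estimate the wave for $t\in[0,R_0]$, start it at a time $t_0\in[-R_0,-R_0/2]$. Raise \eqref{both} to the power $p$ and average in $t_0$. Negative times are symmetric, and Theorem \ref{sq} follows.

To prove \eqref{both}, define $R$ by $R=\theta^2R_0$. Split $a$ smoothly into $O(\theta^{-d-k})$ pieces of diameter $c\theta$. For each piece, make an affine change of frequency variables and subtract an affine function from $h$. We may then assume that the piece is centered at $0$, that $h(0)=0$ and $\nabla h(0)=0$, and that $\nabla^2h(0)=\operatorname{diag}(I_d,0)$. These changes are uniformly controlled.

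Near $0$, use $v=\nabla_\xi h$ and $\lambda$ as coordinates, and put $\mathcal L(v,\lambda)=v\cdot\xi-h$. The rank condition gives
\[
\nabla_\lambda^2\mathcal L=-(h_{\lambda\lambda}-h_{\lambda\xi}h_{\xi\xi}^{-1}h_{\xi\lambda})=0.
\]
So $\mathcal L$ is affine in $\lambda$, and its second order Taylor polynomial is $\frac12|v|^2$.

Now rescale, replacing $h$ by $\theta^{-2}h(\theta\,\cdot)$ and $I_{R_0}$ by $I_R$. Then $\mathcal L$ becomes $\theta^{-2}\mathcal L(\theta\,\cdot)$. Its Taylor polynomial of degree $M$ has the form $\frac12|v|^2+\Pi$, with remainder $O(\theta^{M-1})=O(R^{-1})$ in every $C^j$ norm. By the implicit function theorem, $h$ differs from the corresponding model phase by $O(R^{-1})$ in every $C^j$ norm. For $|t|\le2R$, the two propagators therefore differ by convolution with a uniformly Schwartz kernel. We may thus assume that $h$ is a model phase and that the Fourier supports lie in $B(0,1/2)$. In the setting of Theorem \ref{sq} we have $B\lesssim R^{C\eta}$, because the original gradient $\nabla h$ is a Lipschitz function of $v$.

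Finally, choose a Schwartz function $\beta$ with Fourier support in the unit ball whose integer translates sum to $1$. Put $f_\tau^\nu=\beta(X/R-\nu)f_\tau$. For $|t|\le2R$, the frequency-localized kernel of the propagator is $O_A(|X|^{-A})$ when $|X|\gg R$. On the cube of side $R$ centered at $R\nu$, only the $f^{\nu'}$ with $|\nu'-\nu|\le R^\eta$ contribute, up to errors of total size $O_A(R^{-A}\|Sf\|_p)$. Apply Proposition \ref{model} to each $f^\nu$, translated to the origin, and sum the $p$th powers. This proves \eqref{both}.
\end{proof}

\section{A Monge--Amp\`ere majorant}\label{maj}

\subsection{The quaternionic Hessian}
Let $\cX$ be the set of points
\[
(x,t,z,y,\sigma)\in\R^d\times\R\times\R^k\times\C^d\times(\C\setminus0),
\]
with Lebesgue measure. We write
\[
x_n=t,\qquad y_n=\sigma=se^{i\vartheta},\qquad w=y/\sigma,\qquad r=(t^2+s^2)^{1/2}.
\]
Dot products are complex bilinear. For a polynomial $P$, let $P^{(j)}=\partial_jP$ for $j\le d$, and let $P^{(n)}(w)=P(w)-w\cdot\nabla P(w)$. These are the first derivatives of $\sigma P(y/\sigma)$. For $1\le j\le n$, define
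\[
Z_j=\tfrac12\Big(\partial_{x_j}-\sum_{l=1}^kP_l^{(j)}(\bar w)\,\partial_{z_l}\Big),\qquad Y_j=\partial_{y_j}.
\]
These vector fields are divergence free, and they have the following property:
\begin{equation}\label{br}
\begin{gathered}
\text{the only nonzero brackets among }Z,\bar Z,Y,\bar Y\text{ are }[Z_j,\bar Y_l]\text{ and their conjugates,}\\
\text{and }[Z_j,\bar Y_l]=[Z_l,\bar Y_j].
\end{gathered}
\end{equation}

For $\Psi=(\alpha,\beta)\in\C^{2n}$, put $\Psi'=(-\bar\beta,\bar\alpha)$ and
\[
V_\Psi=\alpha\cdot Z+\beta\cdot Y,\qquad L_\Psi=V_\Psi\overline{V_\Psi}+V_{\Psi'}\overline{V_{\Psi'}}.
\]
By \eqref{br}, $L_\Psi$ is real. It is therefore a sum of squares of four real divergence-free fields, and it is formally self-adjoint.

\begin{definition}
A real function $\varphi$ is \emph{plurisubharmonic} (psh) if $L_\Psi\varphi\ge0$ in the sense of distributions for every $\Psi$.
\end{definition}

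For smooth convex $F$, the chain rule gives
\begin{equation}\label{chain}
L_\Psi F(\varphi_1,\varphi_2)\ge\partial_1F\,L_\Psi\varphi_1+\partial_2F\,L_\Psi\varphi_2.
\end{equation}
In particular, regularized maxima of smooth psh functions are psh.

Let $e^1,\dots,e^{2n}$ be the coordinate covectors on $\C^{2n}$. On forms in these covectors, set
\[
d_0=\sum_j(e^j\wedge Z_j+e^{n+j}\wedge Y_j),\qquad d_1=\sum_j(-e^j\wedge\bar Y_j+e^{n+j}\wedge\bar Z_j),\qquad\triangle=d_0d_1.
\]
Then $\triangle\varphi(\Psi,\Psi')=L_\Psi\varphi$. Define $\MA$ by
\[
\triangle\varphi_1\wedge\dots\wedge\triangle\varphi_n=\MA(\varphi_1,\dots,\varphi_n)\bigwedge_{j=1}^ne^j\wedge e^{n+j},
\]
and write $\MA(\varphi)=\MA(\varphi,\dots,\varphi)$. This is a constant multiple of the mixed Moore determinant. We use two facts of linear algebra \cite{Al,WW,Wa}:
\begin{itemize}
\item $\MA(\varphi_1,\dots,\varphi_n)\ge0$ at a point where $L_\Psi\varphi_j\ge0$ for all $\Psi$ and $j$.
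\item $\MA(\varphi)=0$ at a point where $L_\Psi\varphi\ge0$ for all $\Psi$, with equality for some $\Psi\ne0$.
\end{itemize}

Property \eqref{br} gives $d_0^2=d_1^2=d_0d_1+d_1d_0=0$. Hence $\triangle\varphi$ is closed under $d_0$ and $d_1$. Two integrations by parts then show that, for smooth functions with $\varphi_0$ compactly supported,
\begin{equation}\label{ibp}
\int\varphi_0\MA(\varphi_1,\varphi_2,\dots,\varphi_n)=\int\varphi_1\MA(\varphi_0,\varphi_2,\dots,\varphi_n).
\end{equation}

If $\varphi$ depends only on $(x_j,y_j)\in\R^3$, then $\triangle\varphi=\frac14(\Delta\varphi)\,e^j\wedge e^{n+j}$, where $\Delta$ is the Laplacian on $\R^3$. In particular, $\varrho=1/r$ satisfies $\triangle\varrho=0$.

We can now state the result of this section. Let $\Omega=\{(y,\sigma):|w|\le1,\ 2\le s\le3\}$. The letter $Q$ denotes a unit lattice cube in $(X,t)$-space that meets $\{t\in I_R\}$.

\begin{prop}\label{majorant}
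Let $r_0\ge1$. Let $c_Q\ge0$ be finitely supported, with $\sum c_Q^n=1$. Then there is a function $\Phi$ on $\cX$ with the following properties.
\begin{enumerate}
\item $0\le\Phi\lesssim1$, and $-\Phi$ is psh.
\item $\Phi\gtrsim c_Q$ on $Q\times\Omega$.
\item $\Phi(X+b,t,y,\sigma)\lesssim\langle b\rangle^{C}\Phi(X,t,y,\sigma)$ for all $b\in\R^{d+k}$.
\item $\displaystyle\int_{s\ge1,\ r\le r_0}\Phi^n\,\langle x/R\rangle^{-d}\langle y\rangle^{-5d}\lesssim_{r_0}R^{-1}(\log R)^d$.
\end{enumerate}
\end{prop}

\subsection{An envelope on a homogeneous space}
Let $\widetilde\cX$ consist of the points $(\mathbf x,\mathbf z,z^0,y,\sigma)$, where $\mathbf x\in\C^n$, $z^0\in\R^k$, and $(y,\sigma)$ is as before. Here $\mathbf z$ is a linear functional on the complex polynomials of degree at most $M$ in $d$ variables. Its coordinates are $\mathbf z_I=\mathbf z(\pi_I)$, where the $\pi_I$ are the monomials. On $\widetilde\cX$, define
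\[
Z_j=\partial_{\mathbf x_j}-\sum_I\pi_I^{(j)}(\bar w)\,\partial_{\mathbf z_I},\qquad Y_j=\partial_{y_j}.
\]
Property \eqref{br} and all its consequences still hold. The projection $\widetilde\cX\to\cX$ given by
\[
x_j=\operatorname{Re}\mathbf x_j,\qquad z_l=z_l^0+\operatorname{Re}\mathbf z(P_l)
\]
carries these fields to the earlier ones. It identifies $\widetilde\cX$ with $\cX\times\R^D$, with fiber coordinate $\kappa=(\operatorname{Im}\mathbf x,\mathbf z)$.

Write $\mathbf x=(\mathbf x',\mathbf x_n)$, and consider the following affine maps.
\begin{itemize}
\item Translations in $(\mathbf x,\mathbf z,z^0)$.
\item Dilations $(\mathbf x,\mathbf z,y,\sigma)\mapsto(c\mathbf x,c\mathbf z,\bar cy,\bar c\sigma)$, for $c\in\C\setminus0$.
\item Boosts $\mathbf x'\mapsto\mathbf x'+\mathbf x_nb$, $y\mapsto y+\sigma\bar b$, $\mathbf z(P)\mapsto\mathbf z(P(\cdot+b))$, for $b\in\C^d$.
\end{itemize}
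They preserve the span of the $Z_j$, which is cut out among the $(1,0)$-vectors in $(\mathbf x,\mathbf z)$ by the equations
\[
d\mathbf z(P)+\nabla P(\bar w)\cdot(d\mathbf x'-\bar w\,d\mathbf x_n)+P(\bar w)\,d\mathbf x_n=0.
\]
Each map acts on the frame $Z$ by a constant matrix, and on the frame $Y$ by the conjugate matrix. It therefore preserves psh functions. These maps generate a Lie group acting transitively on $\widetilde\cX$.

The function
\[
\psi=1+|\mathbf x|^2+|\mathbf z|^2+|z^0|^2+|y|^2+|\sigma|^2+|\sigma|^{-2}
\]
is proper on $\widetilde\cX$. It is psh by \eqref{chain}, since it is a sum of squared moduli of functions killed by $\bar Z$ and $\bar Y$.

\begin{lemma}\label{env}
Let $0\le W\in C_c^\infty(\widetilde\cX)$ and $\varepsilon>0$, and put $g=\varepsilon\psi-W$. There is a locally Lipschitz psh function $U$ with
\[
\varepsilon\psi-\|W\|_\infty\le U\le g
\]
such that $\triangle U$ is locally bounded. Almost everywhere, $\MA(U)=0$ on $\{U<g\}$, and $\MA(U)\lesssim|\triangle g|^n$ on $\{U=g\}$.
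\end{lemma}

\begin{proof}
Call $\varphi$ a competitor if it is smooth, psh and at most $g$. Let $U$ be the supremum of all competitors. One competitor is $\varepsilon\psi-\|W\|_\infty$. Constants in this proof may depend on $W$ and $\varepsilon$, except in the final inequality.

Let $T_\tau$ be a one-parameter subgroup with bounded generator, and let $|\tau|\le1$. The first two derivatives of $g\circ T_\tau$ in $\tau$ are $O(\psi)$, and $\psi\le\varepsilon^{-1}(g+\|W\|_\infty)$. For competitors $\varphi_1,\varphi_2$, it follows that
\[
\varphi_1\circ T_\tau\le(1+C|\tau|)g+C|\tau|,\qquad
\tfrac12(\varphi_1\circ T_\tau+\varphi_2\circ T_{-\tau})\le(1+C\tau^2)g+C\tau^2.
\]
After subtracting the constant and dividing by the factor, the left sides are competitors. So both inequalities hold with $U$ in place of $\varphi_1$, $\varphi_2$ and $g$.

By transitivity, the first inequality shows that $U$ is locally Lipschitz. Given a point $q$ and a small vector $b$, we can choose the subgroup and $\tau=O(|b|)$ so that $T_{\pm\tau}q=q\pm b+O(|b|^2)$. The second inequality then shows that $U$ is locally semiconcave.

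Taking regularized maxima and using compactness, we see that $U$ is a locally uniform limit of competitors. Hence $L_\Psi U\ge0$. Since $L_\Psi$ is a sum of squares, semiconcavity bounds $L_\Psi U$ locally from above. Thus $\triangle U$ is locally bounded. By Alexandrov's theorem, $U$ has a second order Taylor expansion almost everywhere, and $\triangle U$ is computed from it.

Let $q$ be such a point, with Taylor polynomial $\pi$. Suppose that $U(q)<g(q)$ and that $L_\Psi U(q)>0$ for all $\Psi\ne0$. For small $\delta$, and then small $\rho$, the function
\[
\pi-\delta|\cdot-q|^2+\delta\rho^2/2
\]
is psh and smaller than $g$ on $\overline{B(q,\rho)}$. It is smaller than $U$ on the boundary of this ball, and larger than $U$ at $q$. Glue it, by a regularized maximum, to a competitor uniformly close to $U$ on the ball. This produces a competitor exceeding $U$ at $q$, a contradiction. Hence $\MA(U)(q)=0$.

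If instead $U(q)=g(q)$, then $g-U$ has a minimum at $q$. So $0\le L_\Psi U\le L_\Psi g$ there, which gives the last assertion.
\end{proof}

\begin{lemma}\label{blocki}
Let $U$ be as above. Let $\gamma_1,\dots,\gamma_n$ be smooth psh functions with $-B_j\varrho\le\gamma_j\le0$. Then
\[
\int\varrho^{1-n}(-U)_+^n\MA(\gamma_1,\dots,\gamma_n)\le n!\,B_1\cdots B_n\int_{U<0}\varrho\MA(U).
\]
\end{lemma}

\begin{proof}
The set $\{U\le0\}$ is compact. Let $F\ge0$ be smooth and convex, vanishing on $[0,\infty)$, and put $\varphi_0=\varrho F(U/\varrho)$. This is a convex function of $(U,\varrho)$, and $\triangle\varrho=0$. So \eqref{chain} gives $L_\Psi\varphi_0\ge F'(U/\varrho)L_\Psi U$ almost everywhere.

We may use $U$ and $\varphi_0$ in \eqref{ibp}. Indeed, $U$ is locally Lipschitz, so by Friedrichs' commutator lemma its mollifications $U_\delta$ satisfy $\triangle U_\delta\to\triangle U$ in every $L^q_{\rm loc}$ with $q<\infty$. Their gradients converge in the same sense.

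Let $\mathcal R$ stand for the list $\gamma_1,\dots,\gamma_{j-1}$ followed by $n-j$ copies of $U$. Since $\gamma_j\le0$, we get
\[
\int\varphi_0\MA(\gamma_j,\mathcal R)=\int\gamma_j\MA(\varphi_0,\mathcal R)\le B_j\int\varrho\,|F'(U/\varrho)|\MA(U,\mathcal R).
\]
Let $F$ increase to $(-\tau)_+^j$, with $|F'(\tau)|\le j|\tau|^{j-1}\mathbf 1_{\tau<0}$. Applying the result for $j=n,\dots,1$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{majorant}}
For $j\le d$, put
\[
\gamma_j^0=-\sum_{c\in\mathbb Z}\langle c/R\rangle^{-1}\big(1+(x_j-c)^2+|y_j|^2\big)^{-1/2}.
\]
This function is psh, and
\[
|\gamma_j^0|\lesssim\log R,\qquad\Delta\gamma_j^0\gtrsim\langle x_j/R\rangle^{-1}\langle y_j\rangle^{-5}.
\]
Let $B_0=r_0\sup|\gamma_j^0|$. Choose $F$ smooth, convex and nondecreasing, with $F\ge-2B_0$ and $F(\tau)=\tau$ for $\tau\ge-B_0$. By \eqref{chain}, the function $\gamma_j=\varrho F(\gamma_j^0/\varrho)$ is psh. It satisfies $-2B_0\varrho\le\gamma_j\le0$, and it equals $\gamma_j^0$ when $r\le r_0$. Set $\gamma_n=-(1+r^2)^{-1/2}$. Then
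\[
\varrho^{1-n}\MA(\gamma_1,\dots,\gamma_n)\gtrsim\nu:=\langle x/R\rangle^{-d}\langle y\rangle^{-5d}\,\mathbf 1_{s\ge1,\ r\le r_0}.
\]

Let $W_0=\sum c_Q\beta_Q$, where the $\beta_Q\ge0$ are translates of one smooth bump on $\cX$ and equal $1$ on $Q\times\Omega$. For $\Lambda\ge1$, let $W=W_0\,\beta_1(\kappa/\Lambda)$, where $\beta_1$ is a bump equal to $1$ on the unit ball of $\R^D$. On $\supp W$ we have $\varrho\lesssim R^{-1}$, and the vector fields have bounded coefficients there.

Let $U$ be given by Lemma \ref{env}. The set $\{U=g<0\}$ lies in $\supp W$. Therefore the two lemmas give
\[
\limsup_{\varepsilon\to0}\int(-U)_+^n\,\nu\lesssim(\log R)^dR^{-1}\int|\triangle W|^n\lesssim(\log R)^dR^{-1}\Lambda^D.
\]
Let $\widetilde\Phi$ be a local weak-$*$ limit of $-U$ as $\varepsilon\to0$. Then $W\le\widetilde\Phi\le\|W\|_\infty$ and $-\widetilde\Phi$ is psh. By convexity, $\int\widetilde\Phi^n\nu$ obeys the same bound.

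Take a smooth probability density $\beta_2$ supported in the unit ball, and set
\[
\Phi_\Lambda=\Lambda^{-D}\int\widetilde\Phi\,\beta_2(\kappa/\Lambda)\,d\kappa.
\]
Then $W_0\le\Phi_\Lambda\lesssim1$, and $\Phi_\Lambda$ satisfies (4) by Jensen's inequality. If $0\le\varphi\in C_c^\infty(\cX)$, testing $\widetilde\Phi$ against $\varphi\,\beta_2(\kappa/\Lambda)$ gives
\[
\int\Phi_\Lambda L_\Psi\varphi\le O_{\varphi,\Psi}(\Lambda^{-1}).
\]
So a weak-$*$ limit of $\Phi_\Lambda$ as $\Lambda\to\infty$ satisfies (1), (2) and (4). Finally, convolve this limit in $X$ with $\langle X\rangle^{-2d-k-2}$. These three properties persist, and (3) now holds. \qed

\section{An almost conserved current}\label{cur}

Fix $\Phi$ as in Proposition \ref{majorant}, and fix a Schwartz function $f$ with Fourier support in the unit ball. For a frequency $\zeta$, write $v=v(\zeta)$ and
\[
\phi_\zeta=X\cdot\zeta-th(\zeta),\qquad\omega=s^{1/2}(w-v).
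\]
Primed letters refer to a second frequency $\zeta'$. Define
\[
G=\int e^{i\phi_\zeta-|\omega|^2/2}\hat f(\zeta)\,d\zeta,\qquad\cE(t,\sigma)=s^{-d}\int\Phi|G|^2\,dX\,dy.
\]
Since $dy=s^{2d}dw$, Plancherel's theorem gives $\cE\lesssim\|f\|_2^2$. We will show that $\cE$ is almost superharmonic on $\R^3\cap\{s>1\}$.

Let $\cP_j$ denote the class of expressions $s^{-j}\mathfrak p$, where $\mathfrak p$ is a polynomial in
\[
\omega,\ \bar\omega,\ \omega',\ \bar\omega',\ v,\ v',\ \lambda,\ \lambda',\ s^{-1/2}
\]
with degree and coefficients $O(1)$. Put
\[
\cG=e^{i(\phi_\zeta-\phi_{\zeta'})-|\omega|^2/2-|\omega'|^2/2},\qquad[\mathfrak p]=\iint\mathfrak p\,\cG\,\hat f(\zeta)\overline{\hat f(\zeta')}\,d\zeta\,d\zeta'.
\]
All such integrals are Schwartz in $(X,y)$, locally uniformly in $(t,\sigma)$. Since $\Phi$ is bounded, inserting and removing cutoffs justifies their use as test functions.

\subsection{Controlling the error terms}

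\begin{lemma}\label{cacc}
Let $\mathfrak p\in\cP_0$ and $A\ge1$. For almost every $(t,\sigma)$ with $s\ge1$,
\[
s^{-d}\int\Phi\,|[\mathfrak p]|\,dX\,dy\lesssim_A\cE+\theta^A\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
Write $\omega=\mu+ib$, so that $\omega'=\mu'+ib$ with the same $b$. For a function $H$ on $\R^d$, let
\[
G_H=\int e^{i\phi_\zeta}H(\mu)\hat f(\zeta)\,d\zeta.
\]
Let $H_\alpha$ be the Hermite functions, let $g_l=\langle b\rangle^{2l}e^{-|b|^2}$, and set
\[
J_j=\sum_{|\alpha|+l\le j}s^{-d}\int\Phi|G_{H_\alpha}|^2g_l\,dX\,dy.
\]
Then $J_0\sim\cE$, and $J_j\lesssim_j\|f\|_2^2$.

By Proposition \ref{majorant}(3), a monomial in $(v,\lambda)$, smoothly cut off in frequency, is a bounded Fourier multiplier on $L^2(\Phi\,dX)$. Expand $\mathfrak p$ into monomials and apply Cauchy--Schwarz. This bounds the left side of the lemma by $O(J_j)$ for some $j=O(1)$.

The operator $\mathcal A=4\sum_{j\le d}(Z_j\bar Z_j+Y_j\bar Y_j)$ is a sum of operators $L_\Psi$, so $\mathcal A\Phi\le0$. It contains no derivatives in $(t,\sigma)$. Since $\xi=v+\nabla_v\Pi(v,\lambda)$, for $j\le d$ we have
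\[
2Z_j\phi_\zeta=v_j+\big(\partial_j\Pi(v,\lambda)-\partial_j\Pi(\bar w,\lambda)\big)+\partial_jP_0(\bar w).
\]
The middle term lies in $\theta\cP_{1/2}$, and the last term is independent of $\zeta$. Also $v-v'=s^{-1/2}(\mu'-\mu)$. Thus, on the amplitude multiplying $e^{i(\phi_\zeta-\phi_{\zeta'})}$, the operator $s\mathcal A$ acts as
\[
-|\mu-\mu'|^2+|\nabla_\mu+\nabla_{\mu'}|^2+\Delta_b+\theta\cP_0.
\]

We now use $(\Delta-|\mu|^2)H_\alpha=-(2|\alpha|+d)H_\alpha$ and $\Delta g_l\ge g_{l+1}-C_lg_l$. Apart from the term containing $\theta$, the function $s\mathcal A(|G_{H_\alpha}|^2g_l)$ is at least
\[
2g_l\sum_{j\le d}\big(|G_{\mu_jH_\alpha}|^2+|G_{\partial_jH_\alpha}|^2\big)+|G_{H_\alpha}|^2\big(g_{l+1}-C_{\alpha,l}\,g_l\big).
\]
The integral of $s\mathcal A(|G_{H_\alpha}|^2g_l)$ against $\Phi\,dX\,dy$ is nonpositive for almost every $(t,\sigma)$. Moreover, $H_{\alpha+e_j}$ is a multiple of $(\mu_j-\partial_j)H_\alpha$. Estimating the $\theta$ term as in the second paragraph, we obtain
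\[
J_{j+1}\lesssim_jJ_j+\theta J_{j+N},
\]
where $N$ depends only on $M$. Induction on $j$ gives $J_j\lesssim_jJ_0+\theta J_{j+N}$. Iterating this $A$ times gives $J_j\lesssim_{j,A}J_0+\theta^AJ_{j+AN}$, which proves the lemma.
\end{proof}

\subsection{The differential inequality}

\begin{lemma}\label{diff}
Let $\chi=\chi(t,s)\ge0$ be smooth and compactly supported in $\{s>1\}$. Then, with $\Delta$ the Laplacian in $(t,\sigma)\in\R^3$,
\[
\int\cE\,\Delta\chi\le C_A\theta\int\big(\cE+\theta^A\|f\|_2^2\big)\big(s^{-2}\chi+s^{-1}|\nabla\chi|\big).
\]
\end{lemma}

\begin{proof}
For real $v$, define
\[
\cZ_v=\tfrac12\sum_{j\le d}(v_j+\bar w_j)Z_j+Z_n,\qquad
\cY_v=e^{i\vartheta}\Big(\tfrac12\sum_{j\le d}(v_j+w_j)Y_j+Y_n\Big),
\]
and put $E_v^\pm=\cZ_v\pm i\cY_v$. The field $\cZ_v$ kills functions of $(y,\sigma)$, while
\begin{equation}\label{Y}
\cY_vs=\tfrac12,\qquad\cY_vw=\frac{v-w}{2s},\qquad\cY_v\bar w=\cY_v\bar\sigma=0.
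\end{equation}
It follows that $E_v^\pm$, $E_{v'}^\pm$ and their conjugates map $\cP_j$ into $\cP_{j+1}$.

We have $s^{-d-1}e^{i\vartheta}=\sigma^{-d/2}\bar\sigma^{-d/2-1}$, and $e^{-i\vartheta}\cY_v$ has divergence $d/(2\sigma)$. Hence
\begin{equation}\label{div}
\operatorname{div}(s^{-d-1}E_v^\pm)=0.
\end{equation}

\emph{Step 1: positivity.} At each point of $\cX$, define $\Psi$ by
\[
V_\Psi=\int e^{i\phi_\zeta-|\omega|^2/2}\hat f(\zeta)\,E_v^+\,d\zeta.
\]
Comparing coefficients gives
\[
V_{\Psi'}=ie^{-i\vartheta}\int e^{-i\phi_\zeta-|\omega|^2/2}\,\overline{\hat f(\zeta)}\,E_v^-\,d\zeta.
\]
Let $L_\Psi$ be formed with the coefficients $\Psi$ frozen at the point. We claim that
\begin{equation}\label{pos}
sL_\Psi=\iint\cG\,\hat f(\zeta)\overline{\hat f(\zeta')}\,\big(E_v^+\,s\,\overline{E_{v'}^+}+E_{v'}^-\,s\,\overline{E_v^-}\big)\,d\zeta\,d\zeta',
\end{equation}
where the products in parentheses are compositions of operators.

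Only the terms in which a coefficient is differentiated need checking. The $\bar Y$-coefficients of $s\overline{E_{v'}^\pm}$ are antiholomorphic in $(y,\sigma)$, so they contribute nothing. Its $\bar Z$-coefficients are $s(\frac12(v'+w),1)$. By \eqref{Y}, $\cY_v$ sends these to $(\frac14(v+v'),\frac12)$, which is symmetric in $v$ and $v'$. The two contributions carry the factors $i$ and $-i$, so they cancel. This proves \eqref{pos}.

\emph{Step 2: approximate first integrals.} We claim that
\begin{equation}\label{first}
E_v^+\cG,\quad E_{v'}^-\cG,\quad\overline{E_{v'}^+}\cG,\quad\overline{E_v^-}\cG\ \in\ \theta\cP_1\,\cG.
\end{equation}
Let $c=\frac12(v+\bar w)$. For a polynomial $F$, write $T_qF=F(q)+\nabla F(q)\cdot(c-q)$, and let $\Pi_\lambda=\Pi(\cdot,\lambda)$. The definition of the model phase gives
\[
2\cZ_v\phi_{\zeta'}=c\cdot v'-\tfrac12|v'|^2+\big(T_{v'}\Pi_{\lambda'}-T_{\bar w}\Pi_{\lambda'}\big)+T_{\bar w}P_0.
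\]
Both $c-v'$ and $c-\bar w$ lie in $\cP_{1/2}$. By Taylor's formula, $T_{v'}\Pi_{\lambda'}$ and $T_{\bar w}\Pi_{\lambda'}$ each differ from $\Pi_{\lambda'}(c)$ by an element of $\theta\cP_1$. The last term is independent of $\zeta'$. Subtracting this formula from the one with $\zeta'=\zeta$, we find
\[
\cZ_v(\phi_\zeta-\phi_{\zeta'})\in\tfrac14(v-v')\cdot(\bar w-v')+\theta\cP_1.
\]
On the other hand, \eqref{Y} gives
\[
\cY_v\tfrac12\big(|\omega|^2+|\omega'|^2\big)=\tfrac14(v-v')\cdot(\bar w-v').
\]
The main terms cancel in $E_v^+\cG$. Exchanging $\zeta$ and $\zeta'$ in these two formulas shows that they also cancel in $E_{v'}^-\cG$. The other two statements follow because $\overline{\cG(\zeta,\zeta')}=\cG(\zeta',\zeta)$.

\emph{Step 3: integration by parts.} Since $-\Phi$ is psh, $-\triangle\Phi$ is a positive matrix-valued measure. So the pairing of $\chi s^{-d}$ with $L_\Psi\Phi$ is nonpositive. By \eqref{pos} and \eqref{div}, this says
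\[
\int\Phi\,s^{-d-1}\iint\hat f(\zeta)\overline{\hat f(\zeta')}\,\big(\overline{E_{v'}^+}\,s\,E_v^++\overline{E_v^-}\,s\,E_{v'}^-\big)(\chi\cG)\,d\zeta\,d\zeta'\le0.
\]
On functions of $(t,s)$, we have $E^\pm=\frac12(\partial_t\pm i\partial_s)$. So the operator in parentheses sends $\chi$ to
\[
\tfrac s2\big(\chi_{tt}+\chi_{ss}+s^{-1}\chi_s\big)=\tfrac s2\Delta\chi.
\]
By \eqref{first}, it sends $\chi\cG$ to an element of
\[
s\,\cG\Big(\tfrac12\Delta\chi+\theta\big(\cP_2\chi+\cP_1\chi_t+\cP_1\chi_s\big)\Big).
\]
The first term contributes $\frac12\int\cE\Delta\chi$, and Lemma \ref{cacc} controls the others.
\end{proof}

For $T\ge1$, define a weight on $\{s>1\}$ by
\[
m_T=s^{2\eta-2}(T^2+r^2)^{-\frac12-4\eta}.
\]
Note that $\int m_T\,dt\,d\sigma\lesssim1$.

\begin{lemma}\label{green}
There are $c,r_0>0$, depending only on $\eta$, with the following property. Let
\[
\mathcal B_T=\{s>\max(1,cT),\ r\le r_0T\}.
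\]
If $R$ is sufficiently large in terms of $A$, then
\[
\int\cE\,m_T\lesssim_A\int_{\mathcal B_T}\cE\,m_T+\theta^A\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
Let $q=T^2+r^2$, $\Theta=(s^\eta-1)_+^2$ and $\chi=\Theta q^{-1/2-4\eta}$. This function is $C^{1,1}$, and on $\{s>1\}$,
\[
s^{-2}\chi+s^{-1}|\nabla\chi|+|\nabla^2\chi|\lesssim m_T.
\]
Since $\cE$ is bounded, Lemma \ref{diff} applies to $\chi$ by approximation. For $s>1$,
\[
q^{\frac12+4\eta}\Delta\chi=\Delta\Theta+\frac{1+8\eta}q\Big(\frac{8\eta r^2-3T^2}q\,\Theta-2s\Theta'\Big),\qquad\Delta\Theta\ge2\eta^2s^{2\eta-2}.
\]
The second term is $O(s^{2\eta}/q)$. For small $c$, it is therefore at least $-\eta^2s^{2\eta-2}$ when $s\le c\sqrt q$.

At any other point outside $\mathcal B_T$, we have $r>r_0T$ and $s>cr_0$. If $r_0$ is large, then $s^\eta\ge3$ there, so $2s\Theta'\le6\eta\Theta$. Also $8\eta r^2-3T^2\ge6\eta q$. The second term is then nonnegative.

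Thus $\Delta\chi\ge\eta^2m_T$ outside $\mathcal B_T$, while $|\Delta\chi|\lesssim m_T$ everywhere. For large $R$, the term $C_A\theta\int\cE m_T$ coming from Lemma \ref{diff} can be absorbed into the left side.
\end{proof}

\section{Completion of the proofs}\label{fin}

\subsection{Proof of Proposition \ref{model}}
Let $u=e^{-ith(D)}f$, and put $N_Q=\int_{Q\times\Omega}|G|^2$. Suppose that $(y,\sigma)\in\Omega$ and $|t-t'|\le1$. Then $u(\cdot,t)$ is obtained from $G(\cdot,t',y,\sigma)$ by the multiplier
\[
e^{-i(t-t')h(\zeta)+s|w-v(\zeta)|^2/2},
\]
smoothly cut off in frequency. Its kernel is uniformly Schwartz. So $\sup_Q|u|^2$ is bounded by a rapidly decaying average of the $N_{Q'}$ in the same time slab, and
\begin{equation}\label{cubes}
\|u\|_{L^p(\R^{d+k}\times I_R)}^2\lesssim\|N_Q\|_{\ell^{p/2}}.
\end{equation}

We estimate the right side by duality. Let $c_Q\ge0$ be finitely supported with $\sum c_Q^n=1$. Take $\Phi$ from Proposition \ref{majorant}, with $r_0$ as in Lemma \ref{green}. Define $G_\tau$ and $\cE_\tau$ from $f_\tau$, using the same $\Phi$.

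By H\"older's inequality, $\|f\|_2^2+\sum\|f_\tau\|_2^2\lesssim R^C\|f\|_*^2$. Choose $A$ so large that all the terms containing $\theta^A$ below are $O(R^{-2}\|f\|_*^2)$.

Proposition \ref{majorant}(2) and Lemma \ref{green} with $T=R$ give
\[
R^{-1-8\eta}\sum_Qc_QN_Q\lesssim\int\cE\,m_R\lesssim\int_{\mathcal B_R}\cE\,m_R+R^{-2}\|f\|_*^2.
\]
On $\mathcal B_R$ we have $s\gtrsim R$. For each $w$, at most $B$ of the sets $v(\supp\hat f_\tau)$ come within distance $R^{\eta-1/2}$ of $w$. By Plancherel and the Gaussian factor, the remaining pieces contribute $O(R^Ce^{-c'R^{2\eta}}\|f\|_*^2)$ to $\cE$. Cauchy--Schwarz therefore gives
\[
\cE\lesssim B\sum_\tau\cE_\tau+R^{-2}\|f\|_*^2\qquad\text{on }\mathcal B_R.
\]
Since $m_R\le m_1$, we can apply Lemma \ref{green} with $T=1$ to each $f_\tau$. This yields
\[
R^{-1-8\eta}\sum_Qc_QN_Q\lesssim B\int_{s\ge1,\ r\le r_0}\Phi\sum_\tau|G_\tau|^2+BR^{-2}\|f\|_*^2.
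\]

In this last region, $G_\tau$ is the convolution of $f_\tau$ with a kernel that is independent of $\tau$ and decays rapidly in both $X$ and $y$. H\"older's inequality and Proposition \ref{majorant}(4) bound the integral by a constant times
\[
R^{-\frac1n}(\log R)\Big(\int_{s\ge1,\ r\le r_0}\Big(\sum_\tau|G_\tau|^2\Big)^{p/2}\langle x/R\rangle\langle y\rangle^5\Big)^{2/p}\lesssim R^{-\frac1n}(\log R)\,\|f\|_*^2.
\]
As $1-\frac1n=\frac2p$, we conclude that
\[
\|N_Q\|_{\ell^{p/2}}\lesssim BR^{\frac2p+9\eta}\|f\|_*^2.
\]
Together with \eqref{cubes}, this proves Proposition \ref{model}, and hence Theorems \ref{main} and \ref{sq}. \qed

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor1}]
The Hessian of $\phi$ is positive semidefinite of rank $m-1$. Apply Theorem \ref{main} with $d=m-1$, $k=1$ and $R\sim\lambda$, and rescale. The part of the propagator at frequency $\lambda\ge1$ then has norm $O(\lambda^\epsilon)$ at $p=\frac{2m}{m-1}$. Its $L^\infty$ norm is $O(\lambda^{(m-1)/2})$ for $t\in[1,2]$, by \cite{SSS}. Interpolate and sum over dyadic $\lambda$. The low-frequency part has an integrable kernel.
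\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By \cite[Theorem 1.12 and its proof]{GLX}, there are a local diffeomorphism $\alpha$ with $\alpha(0)=0$ and smooth functions $\mathbf B,h_0,q,g$ such that
\[
\psi(\alpha(t);y,1)+\mathbf B(t)\cdot y=th_0(y)+q(y)+g(t).
\]
Setting $t=0$ shows that $q$ is affine. By homogeneity,
\[
\psi(\alpha(t);\xi)=t\,\xi_mh_0(\xi'/\xi_m)+b(t)\cdot\xi
\]
for a smooth curve $b$. The Hessian of $h_0$ is definite. So, up to sign, $\xi_mh_0(\xi'/\xi_m)$ is convex with Hessian of rank $m-1$. The term $b(t)\cdot\xi$ only translates the solution. The corollary now follows from Theorem \ref{main} by rescaling.
\end{proof}

\end{document}
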